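\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Remarks}[equation]{Remarks}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\proj}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Div}{\operatorname{Div}}
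\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Eu}{\operatorname{Eu}}
\newcommand{\SW}{\operatorname{SW}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Res}{\operatornamewithlimits{Res}}

\begin{document}

\title[Tate and Bloch conjectures for $p_g=0$]
{The Tate and Bloch conjectures\\ for surfaces of general type with $p_g=0$\\
in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Chow motive of a surface of general type with $p_g=0$ over an algebraically closed field of any characteristic is a sum of Lefschetz motives. This gives the Tate conjecture and Bloch's conjecture for these surfaces in positive characteristic, with no liftability assumption. The same holds if $b_1=0$ and $\chi(\cO)=1$, so the Picard scheme may be nonreduced. The proof carries the residue method of G\"ottsche, Nakajima and Yoshioka from Donaldson invariants to Chow groups.
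\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth connected projective surface over an algebraically closed field $k$. We write $K$ for its canonical class, $p_g=h^2(\cO_X)$ for its geometric genus, $b_i$ for its $\ell$-adic Betti numbers and $\rho$ for its Picard number. Chow groups have rational coefficients unless we say otherwise.

Suppose that $b_1=0$. Let $o\in X$ be a point, and let $\{h_i\}$, $\{h_i^\vee\}$ be dual bases of $\Pic(X)\otimes\Q$. When $p_g=0$, the diagonal is expected to satisfy
\begin{equation}\label{eq:diag}
 \Delta=o\times X+X\times o+\sum_{i=1}^{\rho}h_i\times h_i^\vee
 \qquad\text{in }\CH_2(X\times X).
\end{equation}

This formula contains two conjectures. Acting on $0$-cycles, it says that all points of $X$ are rationally equivalent. This is Bloch's conjecture \cite{Bl}. Acting on cohomology, it says that $\rho=b_2$. Over $\C$ the latter is the Lefschetz $(1,1)$-theorem, but in characteristic $p$ it is a case of the Tate conjecture \cite{Ta}. Indeed, if $X$ is defined over $\mathbb F_q$ and $p_g=0$, every eigenvalue of Frobenius on $H^2$ is $q$ times a root of unity, so all of $H^2$ should be algebraic.

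Let us recall what is known. Complex surfaces not of general type were treated by Bloch-Kas-Lieberman \cite{BKL}, using genus $1$ fibrations. In characteristic $p$ such fibrations give $\rho=b_2$ for Enriques surfaces \cite{BM}, and Kawabe \cite{Kaw} extended the result of \cite{BKL} to all characteristics. The problem is therefore about surfaces of general type. For a long time these were handled one family at a time, for example by Inose-Mizukami \cite{IM}, Kimura \cite{Ki} and Voisin \cite{V2}. A recent preprint of OpenAI \cite{OAI} proves Bloch's conjecture for all \emph{complex} surfaces with $p_g=0$. By specialization, it gives \eqref{eq:diag} for surfaces which lift to characteristic $0$. Since the minimal surfaces in question are bounded, this takes care of sufficiently large $p$, with no explicit bound. For a surface which does not lift, even $\rho=b_2$ was not known in general, as far as we are aware.

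Our main result (Theorem~\ref{thm:main}) is that \eqref{eq:diag} holds, in every characteristic, for every surface of general type with
\begin{equation}\label{eq:hyp}
 b_1=0,\qquad \chi(\cO_X)=1.
\end{equation}
All surfaces of general type with $p_g=0$ satisfy \eqref{eq:hyp}. The condition also allows $h^1(\cO_X)=p_g>0$, which happens only in characteristic $p$, for instance for nonclassical Godeaux surfaces \cite{Li}. We deduce the Tate conjecture for all powers of $X$ and, over a finite field, the finiteness of the Brauer group and Parshin's conjecture (Corollary~\ref{cor:main}).

The method comes from the proof of Witten's conjecture for projective surfaces by G\"ottsche-Nakajima-Yoshioka \cite{GNY}. They start from Mochizuki's formula \cite{Moc}, which is obtained by localization on a space of rank $2$ sheaves with sections. Its terms are Seiberg-Witten invariants multiplied by integrals over Hilbert schemes of points. They identify these integrals with residues of a rational differential at a pole of high order, and evaluate them at the other poles. They also find that the formula is overdetermined, so that it imposes sum rules on the surface.

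We look for such a sum rule with values in a Chow group. Let $X$ be minimal, $d=(K^2)$ and $m=d+2$. Localization on a space of rank $2$ sheaves with two sections gives a relation in $\CH_{2m}(X^{2m})$, with one term for each decomposition of $4K$ into two effective classes. We project the relation to the transcendental part of each factor $X$. By the Hodge index theorem only $0+4K$ and $K+3K$ survive (Theorem~\ref{thm:sum}), whatever the N\'eron-Severi lattice is. This matters in characteristic $p$, where the rank of the lattice is one of the things to be determined.

The term $0+4K$ is an integral over the Hilbert scheme of $4d+2$ points. We show that it is the residue at $w=0$ of
\[
 \frac{(1-2w)^{2d-2}}{w^{3d+1}(1-w)}\,dw.
\]
The only other pole is the simple pole $w=1$, so the residue is $1$. The term $K+3K$ is nonnegative. Hence the two terms cannot cancel, and the sum rule forces the transcendental part of the diagonal to vanish.

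Several other ideas are borrowed. Relations from the polar part of a localization formula were used on moduli spaces of curves by Marian-Oprea-Pandharipande \cite{MOP0}. Our moduli space is a variant of the Quot schemes of Oprea-Pandharipande \cite{OP}, and the description of its fixed loci follows D\"urr-Kabanov-Okonek \cite{DKO} and Kool \cite{Ko}. The recursion in \S\ref{subsec:taut} is due to Ellingsrud-G\"ottsche-Lehn \cite{EGL}, and was used in Chow groups by Voisin \cite{V1}. We know \cite{OAI} only through its statement and do not use it. We claim no novelty in characteristic $0$, nor for any step which the two proofs may share.

\section{Preliminaries (I) -- The diagonal and Seiberg-Witten invariants}

We assume \eqref{eq:hyp} in this section. Numerical equivalence is denoted by $\equiv$.

\subsection{The transcendental part of the diagonal}

Let $\pi\in\CH_2(X\times X)$ be the left hand side of \eqref{eq:diag} minus the right hand side. It is a symmetric correspondence with $\pi\circ\pi=\pi$. It annihilates $[X]$ and all divisor classes. We have
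\[
 \deg(\pi\cdot\Delta)=c_2(X)-2-\rho=b_2-\rho\ge0.
\]
For $m\ge1$ we put
\[
 \Pi_m=\sum\ \prod_{\{a,b\}}\pr_{ab}^*\pi\ \in\CH_{2m}(X^{2m}),
\]
where the sum runs over the $(2m-1)!!$ partitions of $\{1,\dots,2m\}$ into pairs, and the product over the pairs of the partition.

\begin{Lemma}\label{lem:trace}
If $\Pi_m=0$ for some $m\ge1$, then $\pi=0$.
\end{Lemma}

\begin{proof}
Let $m\ge2$. We intersect $\Pi_m$ with the diagonal of the last two factors and push forward to $X^{2m-2}$. The partitions containing $\{2m-1,2m\}$ give $(b_2-\rho)\Pi_{m-1}$. Since $\pi\circ\pi=\pi$, the others give $(2m-2)\Pi_{m-1}$. As $b_2-\rho+2m-2>0$, we get $\Pi_{m-1}=0$. Finally $\Pi_1=\pi$.
\end{proof}

Take a partition of $\{1,\dots,r\}$, and a homogeneous class $\gamma_B\in\CH_*(X)$ for each block $B$. Push $\gamma_B$ forward along the small diagonal $X\to X^B$. We call the exterior product of the resulting classes a \emph{diagonal monomial} on $X^r$. It is a \emph{pairing} if all blocks have two elements and all $\gamma_B$ are $[X]$.

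\begin{Lemma}\label{lem:blocks}
The correspondence $\pi^{\times 2m}$ annihilates every diagonal monomial of dimension $2m$ on $X^{2m}$ which is not a multiple of a pairing. It sends a pairing to the corresponding term of $\Pi_m$.
\end{Lemma}

\begin{proof}
Suppose that the monomial is not annihilated. Then $\dim\gamma_B=0$ for every block with one element. Hence $\dim\gamma_B\le\#B$ for all blocks, with equality only if $\#B=\dim\gamma_B=2$. Both sides add up to $2m$, so equality holds for every block. The last assertion follows from $(\pi\times\pi)_*\Delta=\pi$.
\end{proof}

\subsection{Virtual classes}

A projective scheme $M$ with a perfect obstruction theory has a virtual tangent complex $T^\vir$ and a virtual class $[M]^\vir$ of dimension $\operatorname{rank}T^\vir$ \cite{BF}. We use three standard facts, all valid over any $k$.

(V1) The derived stack of perfect complexes on $X$ has the tangent complex $R\Hom(E,E)[1]$ at $E$ \cite{TV}. A derived scheme whose tangent complex has amplitude $[0,1]$ induces a perfect obstruction theory on its underlying scheme.

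(V2) The class $[M]^\vir$ is the part of dimension $\operatorname{rank}T^\vir$ of $c(T^\vir)^{-1}\cap c_F(M)$, where $c_F$ is Fulton's canonical class (\cite[Th.~4.6]{Si}, \cite[Ex.~4.1.6, 4.2.6]{Fu}). So it depends only on the scheme $M$ and on the rank and Chern classes of $T^\vir$.

(V3) Suppose that $\Gm$ acts on $M$ and on its obstruction theory, and let $t$ be the equivariant parameter. After inverting $t$, the class $[M]^\vir$ is the push-forward of $[M^{\Gm}]^\vir/\Eu(N)$. Here $[M^{\Gm}]^\vir$ is defined by the fixed part of $T^\vir$, the complex $N$ is the moving part, and $\Eu$ is the equivariant Euler class. See \cite{GP}, and \cite{AKLPR} for an arbitrary ground field.

\subsection{Seiberg-Witten invariants}\label{subsec:SW}

Since $b_1=0$, the group scheme $\Pic^\tau_X$ of numerically trivial line bundles is finite. In particular it is a local complete intersection. Let $\nu$ be its length, and $\nu_0$ the length of its identity component $\Pic^0_X$.

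For a line bundle $L$, let $\Div_L$ be the part of the scheme of effective divisors which lies over the connected component of $L$ in $\Pic_X$. Its reduced scheme is the projective space $|L|$, on which the universal divisor $\cD$ satisfies $\cO(\cD)=L\boxtimes\cO(1)$. Chow groups and Chern classes can be computed there. We put $x=c_1(\cO(1))$. The scheme $\Div_L$ has a perfect obstruction theory with $T^\vir=R\Gamma(\cO_D(D))$, of rank
\[
 \chi(L)-1=(L,L-K)/2.
\]
(See \cite{DKO}, or \S\ref{subsec:pairs} below.) If this is negative, then $[\Div_L]^\vir=0$. Otherwise we set
\[
 \SW(L)=\int_{[\Div_L]^\vir}x^{\chi(L)-1}.
\]

\begin{Proposition}\label{prop:SW}
We have
\[
 \sum_{L\equiv 3K}\SW(L)=\sum_{L\equiv 4K}\SW(L)=\nu,\qquad
 \sum_{L\equiv K}\SW(L)=\nu-1,
\]
provided that $K$ is nef and $(K^2)>0$.
\end{Proposition}

\begin{proof}
Every $L$ in these sums has $\chi(L)\ge1$, and has $H^2(L)=0$ unless $L\cong K$. It is enough to show that $\SW(L)=\nu_0$ if $H^2(L)=0$, and that $\SW(K)=\nu_0-1$.

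Suppose $H^2(L)=0$. On the component of $L$ in $\Pic_X$, the direct image of the Poincar\'e bundle is a complex $C^0\to C^1$ of free modules. Then $\Div_L$ is the zero scheme of a section of $C^1\otimes\cO(1)$ on the bundle of lines in $C^0$. By (V2) its virtual class is the localized Euler class. Hence $\SW(L)=\nu_0$.

Now consider $L=K$, and put $h=h^1(\cO_X)=h^2(\cO_X)$. If $h=0$, then $\Div_K$ is empty and $\nu_0=1$. So the rest of the proof is needed only when the Picard scheme is nonreduced.

Let $h>0$, write $\Pic^0_X=\Spec R$, and let $\cM$ be the Poincar\'e bundle on $X\times\Spec R$. Its direct image is represented by a minimal complex
\begin{equation}\label{eq:min}
 R\xrightarrow{\ y\ }R^h\xrightarrow{\ A\ }R^h.
\end{equation}
Over $R/(y)$ the section $1$ of $\cO_X$ extends to a trivialization of $\cM$, so $R/(y)=k$. Thus $R=S/I$, where $(S,\mathfrak m)$ is the local ring at $0$ of the space $\A^h$ with coordinates $y$. We have $I\subset\mathfrak m^2$, because the tangent space of $\Pic_X$ has dimension $h$. Lift $A$ to a polynomial matrix $A(y)$.

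We claim that the entries of $A(y)y$ generate $I$. If not, they lie in an ideal $I'\subset I$ with $I/I'\cong k$. The bundle $\cM$ does not lift to $S/I'$. Indeed a lift gives a section of $S/I'\to R$, which is surjective since $I\subset\mathfrak m^2$, and this is impossible by length. So the obstruction $\omega\in H^2(\cO_X)$ is nonzero. The obstruction to lifting the direct image of $\cM$ is the cup product with $\omega$ on $R\Gamma(\cO_X)$, which is nonzero on $H^0(\cO_X)$. But \eqref{eq:min} does lift to $S/I'$. This proves the claim.

By Serre duality the direct image of $K\otimes\cM^{-1}$ is the transpose of \eqref{eq:min}. So, after replacing $\A^h$ by a neighborhood of $0$,
\[
 \Div_K=\{(y,[\sigma])\in\A^h\times\proj^{h-1}\mid \sigma A(y)=0,\ A(y)y=0\},
\]
where $\sigma$ is a row vector. This is the zero scheme of the section $(\sigma A,Ay)$ of the rank $2h-1$ bundle
\[
 \operatorname{Ker}\bigl(\cO(1)^h\oplus\cO^h\to\cO(1)\bigr),\qquad (u,u')\mapsto uy-\sigma u'.
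\]
The virtual tangent bundle of this presentation has the class $\cO(1)-\cO$ on $|K|$, as does $R\Gamma(\cO_D(D))$. By (V2), $\SW(K)$ is the degree of the localized Euler class.

To compute it, we regard $A$ as an independent variable. Let
\[
 U=\{Ay=0\}\subset\A^{h^2}\times\A^h,\qquad
 W=\{\sigma A=0,\ Ay=0\}\subset\A^{h^2}\times\A^h\times\proj^{h-1}.
\]
Over $y\neq0$ both are smooth and irreducible of the expected dimension $h^2$, and $W\to U$ is birational. The locus $y=0$ has dimension $h^2-1$ in $W$. In $U$ it is a component $U_0$ of dimension $h^2$ and multiplicity $1$. Hence $[W]$ pushes forward to $[U]-[U_0]$. We apply the refined pull-back along $y\mapsto(A(y),y)$. The classes $[W]$, $[U]$, $[U_0]$ give $0$-cycles of degree $\SW(K)$, $\nu_0$, $1$ respectively.
\end{proof}

\section{Preliminaries (II) -- Hilbert schemes of points}

\subsection{Tautological cycles}\label{subsec:taut}

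Let $X$ be any smooth connected projective surface over $k$. The Hilbert scheme $X^{[n]}$ is smooth and irreducible of dimension $2n$ \cite{Fo}. Let $\cZ\subset X^{[n]}\times X$ be the universal subscheme. A line bundle $H$ on $X$ defines the rank $n$ bundle $H^{[n]}$ with the fiber $H^0(H|_Z)$. We write $s=1/c$ for the Segre class. A subscript $a$ denotes the pull-back which uses the $a^{\mathrm{th}}$ factor of $X^r$.

\begin{Lemma}\label{lem:EGL}
Take a polynomial in the classes $\ch_i(H^{[n]})$, $\ch_i(\cO_{\cZ})_a$, $\Delta_{ab}$, $H_a$, $K_a$, $c_2(X)_a$ on $X^{[n]}\times X^r$. Its push-forward to $X^r$ is a linear combination of diagonal monomials whose $\gamma_B$ are monomials in $H$, $K$, $c_2(X)$. The coefficients are polynomials in the numbers $(H^2)$, $(H,K)$, $(K^2)$, $c_2(X)$. The expression can be chosen independently of $k$, $X$ and $H$.
\end{Lemma}

\begin{proof}
We repeat the argument of \cite{EGL}, to make clear that the characteristic plays no role. Let $n\ge1$, and let $0\to V_1\to V_0\to\cI\to0$ be a locally free resolution of the universal ideal on $X^{[n-1]}\times X$. The scheme $Y$ of invertible quotients $\cL$ of $\cI$ parametrizes nested subschemes of lengths $n-1$ and $n$. It has projections
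\[
 X^{[n-1]}\times X\xleftarrow{\ \varphi\ }Y\xrightarrow{\ \psi\ }X^{[n]}.
\]
It is the zero scheme of a section of $V_1^\vee\otimes\cO(1)$ on $\proj(V_0)$. Let $[Y]^\vir\in\CH_{2n}(Y)$ be the localized Euler class. The projective bundle formula gives
\[
 \varphi_*\bigl(c_1(\cL)^i\cap[Y]^\vir\bigr)=c_i(V_1^\vee-V_0^\vee)=(-1)^ic_i(\cO_{\cZ}).
\]
Over the open set of reduced subschemes the section is regular and $\psi$ is \'etale of degree $n$. So $\psi_*[Y]^\vir=n[X^{[n]}]$. If the new factor $X$ has the label $0$, then in $K$-theory
\[
 \psi^*(\cO_{\cZ})_a=\varphi^*(\cO_{\cZ})_a+\cL\otimes\cO_{\Delta_{0a}},\qquad
 \psi^*H^{[n]}=\varphi^*H^{[n-1]}+\cL\otimes H_0.
\]
Also $\ch(\cO_\Delta)=\Delta\cdot\operatorname{td}(X)^{-1}$. These formulas replace our polynomial by one on $X^{[n-1]}\times X^{r+1}$ with the same push-forward to $X^r$. After $n$ steps we have a polynomial on $X^{r+n}$. By $\Delta^2=\Delta\cdot c_2(X)$ it is a combination of diagonal monomials. Pushing such a monomial forward to $X^r$ replaces each block which disappears by the number $\int_X\gamma_B$.
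\end{proof}

Let $1\le m\le n$. We apply the lemma to
\begin{equation}\label{eq:segre}
 \pr_{X^{2m}*}\Bigl(s_{2n-2m}(H^{[n]})\prod_{a=1}^{2m}[\cZ]_a\Bigr)\in\CH_{2m}(X^{2m}).
\end{equation}
This class is symmetric. After averaging its expression over the symmetric group, all pairings have the same coefficient. We denote it by $C_{n,m}$. It is a universal polynomial in $(H^2)$, $(H,K)$, $(K^2)$, $c_2(X)$.

Now suppose $b_1=0$, and let $\zeta$ be a $0$-cycle on $X$. For $\gamma\in\CH_{2m}(X^{[n_1]}\times X^{[n_2]})$ we define
\begin{equation}\label{eq:Phi}
 \Phi_\zeta(\gamma)=(\pi^{\times2m})_*\pr_{X^{2m}*}
 \Bigl(\gamma\prod_{a=1}^{2m}\bigl([\cZ_1]+[\cZ_2]+\zeta\bigr)_a\Bigr),
\end{equation}
where $\cZ_1$, $\cZ_2$ are the two universal subschemes.

\begin{Proposition}\label{prop:Phi}
If $n_1=0$ and $n_2=n\ge m$, then $\Phi_\zeta(s_{2n-2m}(H^{[n]}))=C_{n,m}\Pi_m$.
\end{Proposition}

\begin{proof}
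Expand the product in \eqref{eq:Phi}. By Lemma~\ref{lem:EGL} every term pushes forward to a combination of diagonal monomials of dimension $2m$. If the term contains $\zeta_a$, then $\{a\}$ is a block of each of them. So Lemma~\ref{lem:blocks} leaves only the pairings in \eqref{eq:segre}.
\end{proof}

\subsection{Lehn's formula}

We introduce variables $w$, $v$, $z$ related by
\begin{equation}\label{eq:var}
 \begin{gathered}
 Q=1-6w+6w^2,\qquad v=\frac{w(1-w)}{Q},\qquad 1+2v=\frac{(1-2w)^2}{Q},\\
 z=v(1+2v)^2=\frac{w(1-w)(1-2w)^4}{Q^3}.
 \end{gathered}
\end{equation}
The following was conjectured by Lehn \cite{Le}.

\begin{Theorem}[\cite{MOP1,V3,MOP2}]\label{thm:Lehn}
For a line bundle $H$ on a smooth complex projective surface,
\[
 \sum_{n\ge0}z^n\int_{X^{[n]}}s_{2n}(H^{[n]})=\frac{(1-w)^{\mathsf a}(1-2w)^{\mathsf b}}{Q^{\mathsf c}},
\]
where $\mathsf a=(H,K)-2(K^2)$, $\mathsf b=((H-K)^2)+3\chi(\cO_X)$ and $\mathsf c=\chi(H)$.
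\end{Theorem}

\section{Sheaves with sections and the sum rule}\label{sec:sum}

In this section $X$ is a minimal surface of general type satisfying \eqref{eq:hyp}. We use a space of sheaves with two sections in place of Mochizuki's master space. It needs no stability parameter, and it is a projective scheme over any field.

\subsection{The moduli space}\label{subsec:pairs}

\begin{Definition}
A \emph{pair} of rank $r$ is a torsion free sheaf $E$ of rank $r$ on $X$ together with an injective homomorphism $\cO_X^r\to E$.
\end{Definition}

\begin{Proposition}\label{prop:moduli}
Pairs with given rank and numerical Chern classes have a projective fine moduli scheme. It has a $\operatorname{GL}_r$-equivariant perfect obstruction theory with
\begin{equation}\label{eq:T}
 T^\vir=R\Hom(\cO_X^r,E)-R\Hom(E,E).
\end{equation}
\end{Proposition}

\begin{proof}
Let $F=E/\cO_X^r$. It has no $0$-dimensional subsheaf, since $E$ is torsion free and $\Ext^1(\cO_y,\cO_X)=0$ for a point $y$. In a flat family of pairs, $F$ is flat, and so it has locally a presentation by a square matrix. The determinant defines a relative effective divisor $D$, the Fitting divisor, whose ideal annihilates $F$. We obtain
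\[
 \cO^r\subset E\subset\cO(D)^r,
\]
compatibly with base change. Hence $F$ is the kernel of a flat quotient of $\cO_D(D)^r$. Conversely such a kernel gives a pair by taking its inverse image in $\cO(D)^r$. So the moduli functor is represented by the closed subscheme of the relative Quot scheme of $\cO_{\cD}(\cD)^r$ on which the Fitting divisor of the kernel is $\cD$. The base is a finite union of schemes $\Div_L$, so this is projective.

By (V1) the moduli scheme underlies a derived scheme whose tangent complex is the cone of $R\Hom(E,E)\to R\Hom(\cO_X^r,E)$, that is, $R\Hom(F,E)[1]$. Its amplitude is $[0,1]$, because $\Hom(F,E)=0$.
\end{proof}

A pair of rank $1$ is $\cO_X\to I_Z(D)$ with $Z\subset D$. By the above proof, the moduli scheme $P(L,n)$ of those with $D\in\Div_L$ and $Z\in X^{[n]}$ is the zero scheme of the tautological section of $\cO(\cD)^{[n]}$ on $\Div_L\times X^{[n]}$. In this case \eqref{eq:T} is $R\Gamma(\cO_D(D))+T_{X^{[n]}}-\cO(\cD)^{[n]}$. So (V2) shows that $[P(L,n)]^\vir$ pushes forward to
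\begin{equation}\label{eq:rank1}
 \Eu(L^{[n]}\otimes e^x)\cap\bigl([\Div_L]^\vir\times[X^{[n]}]\bigr).
\end{equation}
Here and below $e^x$ is a line bundle with the first Chern class $x$.

\subsection{The sum rule}

We fix
\begin{equation}\label{eq:numbers}
 d=(K^2)\ge1,\qquad m=d+2,\qquad n=4d+2.
\end{equation}
Let $P$ be the moduli scheme of rank $2$ pairs with $c_1(E)\equiv4K$ and $c_2(E)=n$. By Riemann-Roch, $\chi(E)=6d+2-n$ and $\chi(E,E)=16d+4-4n$. So the virtual dimension of $P$ is
\[
 2\chi(E)-\chi(E,E)=2n-4d=2m+2d.
\]

Let $\Gm$ act on the two summands of $\cO_X^2$ with weights $t_1=t$ and $t_2=0$. A fixed family of pairs splits into its weight spaces, which are families of pairs of rank $1$. Therefore
\[
 P^{\Gm}=\bigsqcup P(L_1,n_1)\times P(L_2,n_2),
\]
where
\begin{equation}\label{eq:fixed}
 L_1+L_2\equiv4K,\qquad n_1+n_2=n-(L_1,L_2).
\end{equation}
On such a component the universal sheaf $\cE$ is $\cE_1\oplus\cE_2$ with $\cE_i=\cI_{\cZ_i}\otimes L_i\otimes e^{x_i+t_i}$. The fixed part of \eqref{eq:T} is the sum of the virtual tangent complexes of the two factors. So the virtual class is the product of the classes \eqref{eq:rank1}, by (V2). The moving part is
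\begin{equation}\label{eq:N}
 N=R\Hom(\cO_Xe^{t_1}-\cE_1,\cE_2)+R\Hom(\cO_Xe^{t_2}-\cE_2,\cE_1).
\end{equation}
Divide the virtual class by $\Eu(N)$ and push it forward to $X^{[n_1]}\times X^{[n_2]}$. We denote the coefficient of $t^{-2d}$ by
\[
 \gamma(L_1,L_2,n_1,n_2)\in\CH_{2m}(X^{[n_1]}\times X^{[n_2]}).
\]

\begin{Theorem}\label{thm:sum}
In $\CH_{2m}(X^{2m})$ we have
\[
 \sum_{L_2\equiv4K}\Phi_\zeta\bigl(\gamma(\cO_X,L_2,0,n)\bigr)
 +\sum_{\substack{L_1\equiv K,\ L_2\equiv3K\\ n_1+n_2=m}}\Phi_\zeta\bigl(\gamma(L_1,L_2,n_1,n_2)\bigr)=0,
\]
where in each term $\zeta$ is the $0$-cycle $-\frac12(c_1(L_1)^2+c_1(L_2)^2)$.
\end{Theorem}

\begin{proof}
Since $P$ is proper, the equivariant class
\[
 \pr_{X^{2m}*}\Bigl(\prod_{a=1}^{2m}\bigl(-\ch_2(\cE)\bigr)_a\cap\bigl([P]^\vir\times[X^{2m}]\bigr)\Bigr)
\]
is a polynomial in $t$. Its coefficient of $t^{-2d}$ is therefore $0$. We compute this coefficient by (V3) and apply $\pi^{\times2m}$. On a fixed component
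\[
 -\ch_2(\cE)=[\cZ_1]+[\cZ_2]+\zeta-\sum_{i=1}^2\Bigl((x_i+t_i)c_1(L_i)+\frac12(x_i+t_i)^2\Bigr).
\]
A term of the last sum, taken in the $a^{\mathrm{th}}$ factor, produces an exterior product with a divisor or with $[X]$ in that factor. It is annihilated by $\pi$. Hence
\begin{equation}\label{eq:all}
 \sum\Phi_\zeta\bigl(\gamma(L_1,L_2,n_1,n_2)\bigr)=0,
\end{equation}
where the sum runs over all solutions of \eqref{eq:fixed}.

Let us see which terms can be nonzero. Both $L_i$ must be effective, and $(L_i,L_i-K)\ge0$ by \eqref{eq:rank1}. Since $\gamma$ has dimension $2m$, we also need $n_1+n_2\ge m$, that is, $(L_1,L_2)\le3d$. Exchanging the indices $1$ and $2$ replaces $t$ by $-t$ in \eqref{eq:N}, which does not change the coefficient of $t^{-2d}$. So we may assume $(L_1,K)\le(L_2,K)$.

Write $L_1\equiv\lambda K+\xi$ with $(\xi,K)=0$. Then $0\le\lambda\le2$, because $K$ is nef. By the Hodge index theorem $(\xi^2)\le0$, with equality only if $\xi\equiv0$. Our conditions read
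\[
 \lambda(\lambda-1)d+(\xi^2)\ge0,\qquad \lambda(4-\lambda)d-(\xi^2)\le3d.
\]
If $\lambda<1$, the first gives $\lambda=0$ and $\xi\equiv0$. Then the divisor is empty, so $L_1=\cO_X$ and $n_1=0$. If $1\le\lambda\le2$, the second gives $\lambda=1$ and $\xi\equiv0$, and then $n_1+n_2=m$. Thus the left hand side of \eqref{eq:all} is twice the expression in the theorem.
\end{proof}

\section{The partition function and the contact term}

In this section we compute $C_{n,m}$. It is universal, so we may work with complex toric surfaces. As in \cite[\S4.2]{GNY}, the integrals are then products of partition functions of $\C^2$. Here $n\ge m\ge1$ are arbitrary.

\subsection{The partition function}

Let $X$ be a smooth complex projective toric surface. For $\alpha\in H^*(X,\Q)$ we put $\mu(\alpha)=\pr_{X^{[n]}*}([\cZ]\cdot\alpha)$, and
\[
 G(H,\alpha)=\sum_{n\ge0}z^n\int_{X^{[n]}}s(H^{[n]})\exp\mu(\alpha).
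\]
Let the torus act on $\C^2$ with tangent weights $\varepsilon_1$, $\varepsilon_2$. We define
\[
 Z(\varepsilon_1,\varepsilon_2,\eta;z)=\sum_{n\ge0}z^n\int_{(\C^2)^{[n]}}s(\cO^{[n]}\otimes e^\eta)
\]
by the fixed point formula. After choosing equivariant lifts of $H$ and $\alpha$, the equivariant version of $G$ is
\begin{equation}\label{eq:prod}
 \prod_{y}Z\bigl(\varepsilon_1(y),\varepsilon_2(y),H|_y;z\exp(\alpha|_y)\bigr),
\end{equation}
where $y$ runs over the fixed points of $X$.

Put $F=\varepsilon_1\varepsilon_2\log Z$ and $\theta=z\,\partial/\partial z$. The coefficients of \eqref{eq:prod} are power series in the equivariant parameters, as $X^{[n]}$ is proper. Take for $H$ the trivial bundle of weight $\eta$, and for $\alpha$ the class of a fixed point multiplied by a scalar $\lambda$. The derivative of the logarithm of \eqref{eq:prod} at $\lambda=0$ is $\theta F$. Hence $F$ is a power series in $\varepsilon_1$, $\varepsilon_2$, $\eta$, $z$. It is symmetric in $\varepsilon_1$, $\varepsilon_2$. The fixed point formula on $X$ now gives
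\begin{equation}\label{eq:logG}
 \log G(H,\alpha)=\int_XF\bigl(\varepsilon_1,\varepsilon_2,c_1(H);z\exp\alpha\bigr),
\end{equation}
where $\varepsilon_1$, $\varepsilon_2$ stand for the Chern roots of $X$.

\subsection{The contact term}

\begin{Proposition}\label{prop:contact}
If $\alpha\in H^2(X,\Q)$ is orthogonal to $H$ and $K$, then
\[
 G(H,\alpha)=G(H,0)\exp\bigl(T(\alpha^2)/2\bigr),\qquad T=v(1+2v).
\]
\end{Proposition}

\begin{proof}
Let $F_0(z)=F(0,0,0;z)$. By \eqref{eq:logG} the formula holds with $T=\theta^2F_0$. It remains to find $F_0$.

At a fixed point of $(\C^2)^{[n]}$, the tangent space has $2n$ weights and $\cO^{[n]}$ has $n$ weights. All are linear in $\varepsilon_1$, $\varepsilon_2$. Therefore
\[
 Z(\varepsilon_1,\varepsilon_2,\eta;z)=Z\Bigl(\frac{\varepsilon_1}{1+\eta},\frac{\varepsilon_2}{1+\eta},0;\frac z{(1+\eta)^3}\Bigr),
\]
and so $F(0,0,\eta;z)=(1+\eta)^2F_0(z(1+\eta)^{-3})$. Thus the coefficient of $(H^2)$ in \eqref{eq:logG} is $\frac12(3\theta-1)(3\theta-2)F_0$. By Theorem~\ref{thm:Lehn} the same coefficient is $\log(1-2w)-\frac12\log Q=\frac12\log(1+2v)$. We have
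\[
 \theta=\frac{v(1+2v)}{1+6v}\frac{d}{dv},
\]
and hence
\[
 (3\theta-1)(3\theta-2)\,\theta F_0=\theta\log(1+2v)=\frac{2v}{1+6v}.
\]
The operator $(3\theta-1)(3\theta-2)$ is invertible on $\Q[[z]]$. The series $v+3v^2$ solves this equation, since $\theta(v+3v^2)=v(1+2v)$ and
\[
 \frac{9v(1+2v)(1+4v)}{1+6v}-9v(1+2v)+2(v+3v^2)=\frac{2v}{1+6v}.
\]
So $\theta F_0=v+3v^2$ and $T=v(1+2v)$.
\end{proof}

\subsection{The differential}

\begin{Theorem}\label{thm:res}
Let $X$ be a surface over $k$ with $\chi(\cO_X)=1$, and $H$ a line bundle on it. Put $j=n-m$, and let $\mathsf a$, $\mathsf b$, $\mathsf c$ be as in Theorem~\ref{thm:Lehn}. Then
\[
 C_{n,m}=\Res_{w=0}\ w^{-j-1}(1-w)^{\mathsf a-j-1}(1-2w)^{\mathsf b-2m-4j-1}Q^{m+3j-\mathsf c-1}\,dw.
\]
In particular $C_{m,m}=1$.
\end{Theorem}

\begin{proof}
By Noether's formula $c_2(X)=12-(K^2)$. So for fixed $n$, $m$ both sides are universal polynomials in $(H^2)$, $(H,K)$, $(K^2)$. The triples coming from complex toric surfaces with $\rho\ge4$ are Zariski dense, and it is enough to treat these.

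Such a surface has a class $\alpha$ orthogonal to $H$ and $K$ with $(\alpha^2)\ne0$, by the Hodge index theorem. We evaluate $\alpha\times\dots\times\alpha$ on \eqref{eq:segre}. A diagonal monomial of Lemma~\ref{lem:EGL} gives $0$ if it has a block with one element, or with more than two. Only the pairings remain, and
\[
 \int_{X^{[n]}}s_{2j}(H^{[n]})\mu(\alpha)^{2m}=(2m-1)!!\,(\alpha^2)^m\,C_{n,m}.
\]
By Proposition~\ref{prop:contact}, $C_{n,m}$ is then the coefficient of $z^n$ in $G(H,0)T^m$. In other words
\[
 C_{n,m}=\Res_{z=0}\,G(H,0)\Bigl(\frac Tz\Bigr)^mz^{-j}\frac{dz}z.
\]
From \eqref{eq:var} we have
\[
 \frac Tz=\frac Q{(1-2w)^2},\qquad \frac{dz}z=\frac{dw}{w(1-w)(1-2w)Q}.
\]
Substituting these and Theorem~\ref{thm:Lehn}, we obtain the formula.
\end{proof}

\begin{Remarks}
(1) The series $G$ is, up to normalization, the term $\xi_1=0$ of Mochizuki's formula, and the above differential is a form of \cite[(8.1)]{GNY}. The variable $\phi$ used there is related to ours by $v=-\phi^4/2$, and $T$ is their contact term, suitably rescaled. So Proposition~\ref{prop:contact} is contained in that formula. We derived it from Theorem~\ref{thm:Lehn} to avoid a comparison of conventions.

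(2) The points $w=0,1$ lie over $\phi=0$, the point $w=1/2$ over $\phi^4=1$, and the zeros of $Q$ over $\phi=\infty$. The superconformal point $\phi^4=1/3$ is $w=\infty$. The numbers \eqref{eq:numbers} are chosen so that, apart from $w=0$, only a simple pole at $w=1$ is left.
\end{Remarks}

\section{Computation}

We return to the setting of \S\ref{sec:sum} and evaluate the two sums in Theorem~\ref{thm:sum}. We will use
\[
 \chi(L)=1+\binom i2d\qquad\text{for }L\equiv iK.
\]

\subsection{The term $0+4K$}

Let $L_1=\cO_X$, $L_2=L\equiv4K$, $x=x_2$ and $H=L\otimes K$. The scheme $P(\cO_X,0)$ is a reduced point. The first summand of \eqref{eq:N} vanishes, and Serre duality gives
\[
 N=e^t-(10d+1)e^{t-x}+(H^{[n]})^\vee\otimes e^{t-x}.
\]
The class $[\Div_L]^\vir$ has dimension $6d$, so integration over it is $\SW(L)$ times the coefficient of $x^{6d}$. We need the part of codimension $2n-2m=6d$ on $X^{[n]}$ of $\Eu(L^{[n]}\otimes e^x)/\Eu(N)$. It is
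\[
 \sum_{i\ge0}c_i(L^{[n]})\,s_{6d-i}\bigl((H^{[n]})^\vee\bigr)\,\frac{x^{4d+2-i}(t-x)^{i-1}}t.
\]
For $i\ge1$ the last factor is a polynomial in $x$ of degree $4d+1<6d$, so it does not contribute. For $i=0$ its coefficient of $x^{6d}$ is $t^{-2d}$. Hence
\[
 \gamma(\cO_X,L,0,n)=\SW(L)\,s_{6d}(H^{[n]}).
\]
By Propositions~\ref{prop:SW} and \ref{prop:Phi}, the first sum in Theorem~\ref{thm:sum} is $\nu\,C_{n,m}\Pi_m$.

\subsection{Residue at $w=1$}

For $H\equiv5K$ and the numbers \eqref{eq:numbers} we have
\[
 j=3d,\qquad\mathsf a=3d,\qquad\mathsf b=16d+3,\qquad\mathsf c=10d+1.
\]
The exponent of $Q$ in Theorem~\ref{thm:res} is $0$, and the differential becomes
\[
 \Omega=\frac{(1-2w)^{2d-2}}{w^{3d+1}(1-w)}\,dw.
\]
It is regular at $w=1/2$ because $d\ge1$. It is regular at $w=\infty$, where it is $O(w^{-d-4})\,dw$. By the residue theorem
\[
 C_{n,m}=\Res_{w=0}\Omega=-\Res_{w=1}\Omega=1.
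\]
Therefore
\begin{equation}\label{eq:first}
 \sum_{L_2\equiv4K}\Phi_\zeta\bigl(\gamma(\cO_X,L_2,0,n)\bigr)=\nu\,\Pi_m.
\end{equation}

\subsection{The term $K+3K$}

Let $L_1\equiv K$, $L_2\equiv3K$ and $n_1+n_2=m$. Now $\gamma$ is a multiple of the fundamental class of $X^{[n_1]}\times X^{[n_2]}$, so only the ranks of the tautological complexes matter. Since $[\Div_{L_1}]^\vir$ has dimension $0$, we may set $x_1=0$. Then \eqref{eq:rank1} contributes the factor $x_1^{n_1}$, and $\gamma=0$ unless $n_1=0$.

Suppose $n_1=0$, $n_2=m$, and put $x=x_2$. The complexes in \eqref{eq:N} have the following weights and ranks:
\[
 \begin{array}{c|c|c}
 &\text{weight}&\text{rank}\\ \hline
 R\Hom(\cO_Xe^{t_1}-\cE_1,\cE_2)&x-t&\chi(3K)-\chi(2K)=2d\\
 R\Hom(\cO_Xe^{t_2},\cE_1)&t&\chi(K)=1\\
 -R\Hom(\cE_2,\cE_1)&t-x&m-\chi(-2K)=1-2d
 \end{array}
\]
Thus $\Eu(N)$ can be replaced by $t(t-x)$. The class $[\Div_{L_2}]^\vir$ has dimension $3d$, and the coefficient of $x^{3d}$ in $x^{d+2}/(t(t-x))$ is $t^{-2d}$. Hence
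\[
 \gamma(L_1,L_2,0,m)=\SW(L_1)\SW(L_2)\,[X^{[m]}].
\]
Using $C_{m,m}=1$ and Propositions~\ref{prop:SW} and \ref{prop:Phi}, we get
\begin{equation}\label{eq:second}
 \sum_{\substack{L_1\equiv K,\ L_2\equiv3K\\ n_1+n_2=m}}\Phi_\zeta\bigl(\gamma(L_1,L_2,n_1,n_2)\bigr)=(\nu-1)\nu\,\Pi_m.
\end{equation}

\subsection{The Tate and Bloch conjectures}

\begin{Theorem}\label{thm:main}
Let $X$ be a smooth connected projective surface of general type over an algebraically closed field of any characteristic. Suppose that $p_g=0$, or more generally that $b_1=0$ and $\chi(\cO_X)=1$. Then \eqref{eq:diag} holds. Equivalently, the Chow motive of $X$ is $\mathbf 1\oplus\mathbb L^{\oplus\rho}\oplus\mathbb L^{\otimes2}$, where $\mathbb L$ is the Lefschetz motive.
\end{Theorem}

\begin{proof}
A surface of general type has $\chi(\cO_X)>0$. This is classical in characteristic $0$. In characteristic $p$ it follows from the inequality $(K^2)\le32\chi(\cO_X)$ for minimal surfaces of general type \cite{GSZ}. So $p_g=0$ implies $h^1(\cO_X)=0$, and hence \eqref{eq:hyp}.

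If $f\colon X'\to X$ is the blow-up of a point with the exceptional curve $C$, then $\Delta_{X'}=(f\times f)^*\Delta_X-C\times C$. So we may assume that $X$ is minimal. By \eqref{eq:first} and \eqref{eq:second}, Theorem~\ref{thm:sum} says
\[
 \nu^2\,\Pi_m=0.
\]
Lemma~\ref{lem:trace} gives $\pi=0$.
\end{proof}

\begin{Corollary}\label{cor:main}
Let $X$ be as in Theorem~\ref{thm:main}, and let $\ell$ be a prime invertible in $k$.

\textup{(1)} We have $\rho=b_2$, and the integral Chow group of $0$-cycles on $X$ is $\Z$.

\textup{(2)} Suppose that $X$ comes from a surface $X_0$ over a field $k_0$ with the algebraic closure $k$. Then the cycle map
\[
 \CH^i(X_0^r)\otimes\Q_\ell\to H^{2i}(X^r,\Q_\ell(i))^{\operatorname{Aut}(k/k_0)}
\]
is bijective for all $i$ and $r$. In particular the Tate conjecture holds for all powers of $X_0$ when $k_0$ is finitely generated.

\textup{(3)} If $k_0$ is finite, then the Brauer group of $X_0$ is finite, and $K_i(X_0)\otimes\Q=0$ for $i>0$.
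\end{Corollary}

\begin{proof}
The motive of $X^r$ is a sum of powers of $\mathbb L$. So the cycle map $\CH^*(X^r)\otimes\Q_\ell\to H^{*}(X^r)$ is bijective. This gives $\rho=b_2$, and (2) follows by taking invariants.

A positive multiple of \eqref{eq:diag} holds integrally, and shows that the group of $0$-cycles of degree $0$ is annihilated by a positive integer. This group is divisible, as it is generated by images of Jacobians of curves. So it vanishes, and (1) is proved.

The finiteness of the Brauer group is equivalent to the Tate conjecture for $X_0$ by \cite{Ta,Mi}. Finally, by \eqref{eq:diag} the class of $\cO_\Delta$ in $K_0(X\times X)\otimes\Q$ is a sum of exterior products. Hence the identity of $K_i(X)\otimes\Q$ factors through copies of $K_i(k)\otimes\Q$, which vanishes for $i>0$ when $k_0$ is finite \cite{Qu}. The group $K_i(X_0)\otimes\Q$ injects into $K_i(X)\otimes\Q$ by the transfer.
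\end{proof}

\begin{Remarks}
(1) There is no conflict with Mumford's theorem on complex surfaces with $p_g>0$. For those the virtual classes of the linear systems $|3K|$ and $|4K|$ vanish, so the factor $\nu$ in \eqref{eq:first} and \eqref{eq:second} would be replaced by $0$.

(2) In characteristic $p$ one expects \eqref{eq:diag} for every surface with $b_1=0$ and $\rho=b_2$. Our argument says nothing about those with $\chi(\cO_X)>1$.
\end{Remarks}

\begin{thebibliography}{99}

\bibitem{AKLPR} D.~Aranha, A.~Khan, A.~Latyntsev, H.~Park and C.~Ravi, \emph{Virtual localization revisited}, arXiv:2207.01652.

\bibitem{BF} K.~Behrend and B.~Fantechi, \emph{The intrinsic normal cone}, Invent. Math. \textbf{128} (1997), 45--88.

\bibitem{Bl} S.~Bloch, \emph{Lectures on algebraic cycles}, Duke Univ. Math. Ser. IV, 1980.

\bibitem{BKL} S.~Bloch, A.~Kas and D.~Lieberman, \emph{Zero cycles on surfaces with $p_g=0$}, Compositio Math. \textbf{33} (1976), 135--145.

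\bibitem{BM} E.~Bombieri and D.~Mumford, \emph{Enriques' classification of surfaces in char.~$p$, III}, Invent. Math. \textbf{35} (1976), 197--232.

\bibitem{DKO} M.~D\"urr, A.~Kabanov and Ch.~Okonek, \emph{Poincar\'e invariants}, Topology \textbf{46} (2007), 225--294.

\bibitem{EGL} G.~Ellingsrud, L.~G\"ottsche and M.~Lehn, \emph{On the cobordism class of the Hilbert scheme of a surface}, J. Algebraic Geom. \textbf{10} (2001), 81--100.

\bibitem{Fo} J.~Fogarty, \emph{Algebraic families on an algebraic surface}, Amer. J. Math. \textbf{90} (1968), 511--521.

\bibitem{Fu} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem{GNY} L.~G\"ottsche, H.~Nakajima and K.~Yoshioka, \emph{Donaldson = Seiberg-Witten from Mochizuki's formula and instanton counting}, Publ. Res. Inst. Math. Sci. \textbf{47} (2011), 307--359.

\bibitem{GP} T.~Graber and R.~Pandharipande, \emph{Localization of virtual classes}, Invent. Math. \textbf{135} (1999), 487--518.

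\bibitem{GSZ} Y.~Gu, X.~Sun and M.~Zhou, \emph{Slope inequalities and a Miyaoka-Yau type inequality}, J. Eur. Math. Soc. \textbf{25} (2023).

\bibitem{IM} H.~Inose and M.~Mizukami, \emph{Rational equivalence of $0$-cycles on some surfaces of general type with $p_g=0$}, Math. Ann. \textbf{244} (1979), 205--217.

\bibitem{Kaw} D.~Kawabe, \emph{Chow motives of genus one fibrations}, preprint, 2022.

\bibitem{Ki} S.-I.~Kimura, \emph{Chow groups are finite dimensional, in some sense}, Math. Ann. \textbf{331} (2005), 173--201.

\bibitem{Ko} M.~Kool, \emph{Stable pair invariants of surfaces and Seiberg-Witten invariants}, Q. J. Math. \textbf{67} (2016), 365--386.

\bibitem{Le} M.~Lehn, \emph{Chern classes of tautological sheaves on Hilbert schemes of points on surfaces}, Invent. Math. \textbf{136} (1999), 157--207.

\bibitem{Li} C.~Liedtke, \emph{Non-classical Godeaux surfaces}, Math. Ann. \textbf{343} (2009), 623--637.

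\bibitem{MOP0} A.~Marian, D.~Oprea and R.~Pandharipande, \emph{The moduli space of stable quotients}, Geom. Topol. \textbf{15} (2011), 1651--1706.

\bibitem{MOP1} \bysame, \emph{Segre classes and Hilbert schemes of points}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{50} (2017), 239--267.

\bibitem{MOP2} \bysame, \emph{The combinatorics of Lehn's conjecture}, J. Math. Soc. Japan \textbf{71} (2019), 299--308.

\bibitem{Mi} J.~S.~Milne, \emph{On a conjecture of Artin and Tate}, Ann. of Math. \textbf{102} (1975), 517--533. For $p=2$ see also \emph{Values of zeta functions of varieties over finite fields}, Amer. J. Math. \textbf{108} (1986), 297--360.

\bibitem{Moc} T.~Mochizuki, \emph{Donaldson type invariants for algebraic surfaces}, Lecture Notes in Math. 1972, Springer, 2009.

\bibitem{OAI} OpenAI, \emph{Bloch's conjecture for surfaces with $p_g=0$}, preprint, September 2026, \texttt{github.com/openai/math}.

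\bibitem{OP} D.~Oprea and R.~Pandharipande, \emph{Quot schemes of curves and surfaces: virtual classes, integrals, Euler characteristics}, Geom. Topol. \textbf{25} (2021), 3425--3505.

\bibitem{Qu} D.~Quillen, \emph{On the cohomology and $K$-theory of the general linear groups over a finite field}, Ann. of Math. \textbf{96} (1972), 552--586.

\bibitem{Si} B.~Siebert, \emph{Virtual fundamental classes, global normal cones and Fulton's canonical classes}, Frobenius manifolds, Aspects Math. E36, Vieweg, 2004, 341--358.

\bibitem{Ta} J.~Tate, \emph{On the conjectures of Birch and Swinnerton-Dyer and a geometric analog}, S\'eminaire Bourbaki, Exp.~306, 1966.

\bibitem{TV} B.~To\"en and M.~Vaqui\'e, \emph{Moduli of objects in dg-categories}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{40} (2007), 387--444.

\bibitem{V1} C.~Voisin, \emph{On the Chow ring of certain algebraic hyper-K\"ahler manifolds}, Pure Appl. Math. Q. \textbf{4} (2008), 613--649.

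\bibitem{V2} \bysame, \emph{Bloch's conjecture for Catanese and Barlow surfaces}, J. Differential Geom. \textbf{97} (2014), 149--175.

\bibitem{V3} \bysame, \emph{Segre classes of tautological bundles on Hilbert schemes of surfaces}, Algebr. Geom. \textbf{6} (2019), 186--195.

\end{thebibliography}

\end{document}
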